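\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Obar}{\overline{O}}
\newcommand{\one}{\overline{\mathbf{1}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ess}{\operatorname{ess.min}}

\begin{document}

\title[Elliptic schemes and intersections of adelic $\R$-divisors]{Elliptic schemes and intersections of adelic $\R$-divisors in every dimension}
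\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mcE\to S$ be a non-isotrivial elliptic scheme over a variety of dimension $d$, defined over a number field. We prove that the arithmetic intersection number of the metrized divisors of any $d+1$ sections is comparable to the regulator of the sections times the Betti volume of their span. No non-degeneracy hypothesis is needed. The case $d=1$ is a theorem of DeMarco and Mavraki. We deduce that the relative Bogomolov theorem for a subvariety $Z$ of a fibered power of an elliptic surface holds modulo every flat subgroup scheme of codimension greater than $\dim Z$, with a height gap that is independent of the subgroup and grows linearly with the height of the fiber. We also treat the union of these subgroup schemes, under either a height bound or a condition on the projections of $Z$.
\end{abstract}

\maketitle

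\section{Introduction}

Let $S$ be a smooth, geometrically irreducible, quasi-projective variety of dimension $d\geq 1$ over a number field $K\subset\C$, and let $\mcE\to S$ be an elliptic scheme. We always assume that $\mcE$ is non-isotrivial, meaning that the $j$-invariant of its fibers $E_t$ is not constant. Let $E$ be the corresponding elliptic curve over $k=\Kbar(S)$. The group $E(k)$ is finitely generated, and we put
$$V=E(k)\otimes\R.$$

When $S$ is a curve, DeMarco and Mavraki \cite{DM} showed that the Arakelov--Zhang intersection number of two sections has the same order of magnitude as their regulator. Here we find the order of magnitude of the intersection number over a base of any dimension, and we apply the result to unlikely intersections.

\subsection{Heights and the intersection of $d+1$ points}
Each $X\in V$ defines a function $h_X(t)=\hat h_{E_t}(X_t)$ on $S(\Kbar)$. It is the height of an adelically metrized $\R$-divisor $\Dbar_X$ on $S$, in the sense of Yuan and Zhang \cite{YZ}. The curvature of $\Dbar_X$ on $S(\C)$ is the Betti form $\omega_X$, a semipositive $(1,1)$-form of rank at most one.

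Fix any inner product $\langle\cdot,\cdot\rangle$ on $V$, with norm $|\cdot|$. For a subspace $W\subset V$ with orthonormal basis $(Y_i)$, set
$$h_W=\sum_i h_{Y_i},\qquad \Dbar_W=\sum_i\Dbar_{Y_i},\qquad \omega_W=\sum_i\omega_{Y_i}.$$
These do not depend on the basis. The {\bf Betti rank} $\rk W$ is the generic rank of $\omega_W$, so $\rk W\leq\min\{d,\dim W\}$. When $\dim W=d+1$, the {\bf Betti volume} of $W$ is
$$\vol(W)=\frac1{(d+1)!}\int_{S(\C)}\omega_W^d .$$
For a basis $X_0,\dots,X_d$ of such a subspace, we put
$$R(X_0,\dots,X_d)=\vol(W)\,\det\big(\langle X_i,X_l\rangle\big)_{i,l}.$$
We put $R=0$ on linearly dependent tuples. Our main result is the following.

\begin{theorem}\label{main}
Let $\mcE\to S$ be a non-isotrivial elliptic scheme over a variety of dimension $d\geq1$, defined over a number field. There is a constant $c>0$ such that
$$c\,R(X_0,\dots,X_d)\;\leq\;\Dbar_{X_0}\cdots\Dbar_{X_d}\;\leq\;c^{-1}R(X_0,\dots,X_d)$$
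for all $X_0,\dots,X_d\in E(k)\otimes\R$.
\end{theorem}

If $d=1$ and $\langle\cdot,\cdot\rangle$ is the N\'eron--Tate pairing, then every plane has Betti volume $1$, and we recover \cite[Theorem 1.1]{DM}. For $d\geq2$, the Betti volume can be zero, or positive and arbitrarily small; see \S\ref{example}. The theorem says that the intersection number vanishes to exactly the same order.

\subsection{Motivation and context}
The lower bound yields a uniform gap for the heights $h_W$. Write
$$H(t)=\max\{1,h(j(E_t))\},$$
and recall that the essential minimum $\ess$ of a function is the supremum of its infima over the dense Zariski open subsets of $S(\Kbar)$.

\begin{theorem}\label{gap}
In the setting of Theorem \ref{main}, there is a constant $\eps>0$ such that the following hold for every subspace $W\subset V$.
\begin{enumerate}
\item If $\rk W=\dim W$, then $\ess(h_W)=0$.
\item If $\rk W<\dim W$, in particular if $\dim W>d$, then $h_W\geq\eps H$ on a dense Zariski open subset of $S(\Kbar)$.
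\end{enumerate}
\end{theorem}

The open set in (2) may depend on $W$, but $\eps$ does not. To express this in terms of subgroups, let $\mcE\to B$ be an elliptic scheme over a curve. Let $\hat h$ be the sum of the N\'eron--Tate heights of the coordinates on the fibered power $\mcE^m$. For a flat subgroup scheme $G\subset\mcE^m$, define the tube
$$T(G,\eps)=\{z\in\mcE^m(\Kbar):\ \hat h(z-z')\leq\eps H(z)\text{ for some }z'\in G\text{ in the fiber of }z\}.$$
Let $T^{\{r\}}(\eps)$ be the union of these tubes over all $G$ of codimension at least $r$. Because $H\geq1$, they contain the tubes considered in \cite{DM}.

\begin{theorem}\label{scheme}
Let $\mcE\to B$ be a non-isotrivial elliptic scheme over a curve, and let $Z\subset\mcE^m$ be an irreducible subvariety of dimension $d$, all defined over a number field. Assume that $Z$ dominates $B$ and lies in no flat subgroup scheme of positive codimension. Then there is an $\eps>0$ for which none of the following sets is Zariski dense in $Z$:
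\begin{enumerate}
\item $Z\cap T(G,\eps)$, for any flat subgroup scheme $G$ of codimension greater than $d$;
\item $\{z\in Z\cap T^{\{d+1\}}(\eps):\hat h(z)\leq C\,H(z)\}$, for any $C>0$;
\item $Z\cap T^{\{r\}}(\eps)$, for any $r>d$ such that
\begin{equation}\label{projections}
\dim\phi(Z)\geq\min\{d,\;n+d-r\}
\end{equation}
for all surjective homomorphisms $\phi:\mcE^m\to\mcE^n$.
\end{enumerate}
\end{theorem}

For curves, \eqref{projections} is automatic, and (3) gives \cite[Theorem 1.2]{DM}, which in turn extends the theorem of Barroero and Capuano \cite{BC}.

The closest earlier result in higher dimension is K\"uhne's proof of the relative Bogomolov conjecture for fibered products of elliptic curves \cite{Kuhne}. Applied to the image of $Z$ in $\mcE^m/G$, it gives a tube around $G$ that meets $Z$ in a non-dense set, but the width of that tube depends on $G$. For the powers of one non-isotrivial family, part (1) removes this dependence.

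Exact intersections in general abelian schemes are treated by Gao and Habegger \cite{GH} for torsion points, and by Barroero, Capuano, Ge and Tropeano \cite{BCGT} for flat subgroup schemes, using Ge's height bound \cite{Ge}. The non-density theorem of \cite{BCGT} gives (3) with $\eps=0$, under a non-degeneracy hypothesis that forces $\dim\phi(Z)\geq\min\{d,n+d-r+1\}$. So part (3) both thickens the subgroups and relaxes the hypothesis, while parts (1) and (2) need no such hypothesis.

One would like to have (3) for $r=d+1$ without assuming \eqref{projections}. This would contain Pink's conjecture \cite[Conjecture 6.1]{Pink} for the flat subgroup schemes of $\mcE^m$, and we do not prove it. The obstacle is the dependence on $W$ of the open set in Theorem \ref{gap}. For surfaces $Z$, the only case left is that in which some surjection $\mcE^m\to\mcE^3$ maps $Z$ onto a curve.

\subsection{Proof strategy}
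In \cite{DM}, the lower bound comes from strict positivity of the intersection number and compactness of the Grassmannian of $V$. This is not enough when the Betti volume has zeros, so we study an arbitrary sequence of subspaces $W_n$.

The sequence determines a filtration of $E(k)$, according to the size of $\omega_P$ relative to $\omega_{W_n}$. The lowest step of the filtration defines a fibration $S\to S_0$. After rescaling the steps, we use Ax's theorem to show that the limit of the $W_n$ is non-degenerate. Two hyperplanes in the limit then define probability measures on $S_0(\C)$, and monodromy shows that they differ. Finally, the arithmetic Hodge index theorem, applied to a test function on $S_0(\C)$, turns this difference into a lower bound of the right order.

Several of these ideas have earlier sources. The combination of real homomorphisms with Ax's theorem is due to R\'emond \cite{Remond} and Habegger \cite{Habegger}. Measures obtained by omitting a coordinate are compared in \cite{Kuhne}, and intersection numbers are bounded below by local energies in \cite{DKY}. We separate holomorphic from antiholomorphic variables as in \cite{ACZ, DM}. The recent work \cite{OpenAI} on the Zilber--Pink conjecture in a fixed abelian variety also separates scales, rescales, and compares measures on the lowest factor. There the scales are heights of points and the measures are distinguished by a difference map.

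\subsection{Example}\label{example}
Take $d=2$, and let $E$ be the Legendre curve with parameter $\lambda\in k$. Suppose that $E(k)$ contains points $Q_0,Q_1,Q_2$ with abscissas $2,3,4$, and a point $P$ whose abscissa is transcendental over $\Kbar(\lambda)$. The $Q_i$ are independent, but they are pulled back from a curve. Formula \eqref{tensor} below gives
$$R(Q_0,Q_1,Q_2+uP)=u^2R(Q_0,Q_1,P),\qquad R(Q_0,Q_1,P)>0.$$
As $u\to0$, the intersection number tends to $0$ while the Gram determinant has a positive limit. So the Betti volume cannot be left out of Theorem \ref{main}.

\subsection{Outline of the article}
Section \ref{divisors} collects what we need from arithmetic intersection theory and proves the upper bound in Theorem \ref{main}. Section \ref{relations} contains the functional transcendence. In Section \ref{limits} we construct the limit of a sequence of subspaces, and in Section \ref{measures} we distinguish the two measures. The three theorems are proved in Section \ref{proofs}.

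\section{Metrized $\R$-divisors and arithmetic intersection}\label{divisors}

\subsection{Notation}\label{notation}
We are free to enlarge $K$ and to shrink $S$. We may also pass to a generically finite cover of $S$ and extend the inner product, since this multiplies all intersection numbers and Betti volumes by the degree of the cover. We therefore assume that:
\begin{itemize}
\item $K$ is totally imaginary, and all points of $E(k)$ are sections defined over $K$;
\item $\mcE$ is the Legendre curve with a parameter $\lambda$ that has no critical points on $S$;
\item $E(k)$ contains a point $P_*$ with abscissa $2$, and $d-1$ points whose abscissas form a transcendence basis of $k$ over $\Kbar(\lambda)$.
\end{itemize}
The point $P_*$ is not torsion, because its field of definition over $\Kbar(\lambda)$ is ramified at $\lambda=2$, a place of good reduction. Tate's theorem \cite{Tate}, on the curve where $P_*$ is defined, gives a constant $C$ with
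\begin{equation}\label{Tate}
H\leq C\,(h_{P_*}+1).
\end{equation}

A subspace $V'\subset V$ is {\bf rational} if it has a basis $P_1,\dots,P_n$ in $E(k)$. We then write $\pi_{V'}=(\lambda,P_1,\dots,P_n)$ for the induced map from $S$ to the $n$-th fibered power of the Legendre family.

The number $h_W(t)$ is the trace on $W$ of the positive semidefinite form $X\mapsto h_X(t)$. Thus $h_W$ increases with $W$. For subspaces $W,W'$ of a subspace $\Lambda\subset V$, we have
\begin{equation}\label{continuity}
|h_W-h_{W'}|\leq\operatorname{dist}(W,W')\,h_\Lambda,
\end{equation}
where the distance is the operator norm of the difference of the orthogonal projections.

\subsection{Betti forms}
On the universal cover of $S(\C)$, choose a period function $\tau$ and logarithms of a basis of $V$ taken from $E(k)$. By linearity, each $X\in V$ has a holomorphic logarithm $\xi_X=x_X+y_X\tau$, with $x_X$ and $y_X$ real. Put
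$$\alpha(X)=d\xi_X-y_X\,d\tau=dx_X+\tau\,dy_X .$$
This is a real-analytic $(1,0)$-form, linear in $X$, and
$$\omega_X=dx_X\wedge dy_X=\frac{i}{2\operatorname{Im}\tau}\,\alpha(X)\wedge\overline{\alpha(X)}.$$
A deck transformation multiplies all the $\alpha(X)$ by one nowhere vanishing function, so we will not distinguish between a point $t\in S(\C)$ and its lifts. We obtain complex linear maps $\alpha_t:V_\C\to T_t^*S$, and $\dim\alpha_t(W_\C)=\rk W$ for almost every $t$. Here and below, ``almost every'' refers to Lebesgue measure.

For rational $V'$, the image of the codifferential of $\pi_{V'}$ at $t$ is
$$\Omega_t(V')=\C\,d\tau+\alpha_t(V'_\C).$$
Since $P_*$ is algebraic over $\Kbar(\lambda)$ and is not torsion, $\alpha_t(P_*)$ is a multiple of $d\tau$ that is nonzero for almost every $t$. So $\Omega_t(V')=\alpha_t(V'_\C)$ almost everywhere when $P_*\in V'$. In particular, $\rk V=d$.

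We extend $\alpha$ to the exterior algebra of $V$. For a $(d,0)$-form $\sigma$, put $|\sigma|^2=i^{d^2}(2\operatorname{Im}\tau)^{-d}\sigma\wedge\bar\sigma$, so that
$$|\alpha(X_1\wedge\dots\wedge X_d)|^2=\omega_{X_1}\wedge\dots\wedge\omega_{X_d}.$$
These measures have finite mass, by \eqref{mass} below. Hence
$$\mcF=\alpha\big(\textstyle\bigwedge^dV\big),\qquad\text{with}\quad \|\sigma\|^2=\displaystyle\int_{S(\C)}|\sigma|^2,$$
is a finite-dimensional Euclidean space of real-analytic forms.

For $X_0,\dots,X_d\in V$, let $\sigma_i\in\mcF$ be the wedge product of the $\alpha(X_l)$ with $l\neq i$. Then
\begin{equation}\label{tensor}
R(X_0,\dots,X_d)=\frac1{d+1}\Big\|\sum_i(-1)^iX_i\otimes\sigma_i\Big\|^2\leq\sum_i|X_i|^2\|\sigma_i\|^2,
\end{equation}
with the norm taken in $V\otimes\mcF$. Indeed, the tensor is multilinear and alternating in the $X_i$, and for an orthonormal tuple the equality is the definition of the Betti volume.

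\subsection{Metrized divisors}
We use adelic line bundles on quasi-projective varieties as in \cite{YZ}. Heights and arithmetic intersection numbers are divided by $[K:\Q]$, and removing the bar from a symbol denotes its geometric part.

The rigidified line bundle of the zero section of $\mcE$ has a canonical nef adelic extension, obtained by Tate's limiting argument \cite[\S6.1]{YZ}. Its pullback by $P\in E(k)$ is $\Dbar_P$, with height $h_P$ and curvature $\omega_P$. The parallelogram law on $\mcE^2$ passes to the Tate limit, so $P\mapsto\Dbar_P$ is quadratic. It extends to a linear map $q\mapsto\Dbar_q$ on $\operatorname{Sym}^2V$, and $\Dbar_X$ is the image of $X^2$; compare \cite[\S3]{DM} and \cite{Ge}.

Let $\one$ be the trivial bundle with a constant metric of height $1$. We call $\Dbar_q+a\one$ {\bf nef} if $q$ is positive semidefinite and $a\geq0$. For rational $q$ and $a$, this class is nef in the sense of \cite{YZ}. By continuity, all intersection numbers of nef classes are non-negative. We need three further facts.

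\medskip\noindent{\bf Masses.} For integrable $\Lbar_1,\dots,\Lbar_d$, we have \cite[Lemma 5.4.4]{YZ}
\begin{equation}\label{mass}
\one\cdot\Lbar_1\cdots\Lbar_d=L_1\cdots L_d=\int_{S(\C)}c_1(\Lbar_1)\cdots c_1(\Lbar_d).
\end{equation}
Let $f$ be a smooth real function on the complex points of a projective model of $S$. Let $\Obar(f)$ be the trivial bundle with $-\log\|1\|=f$ at the place $v$ given by $K\subset\C$, and with trivial metrics elsewhere. It is integrable, and we denote its curvature by $dd^cf$. With $r_v=2/[K:\Q]$,
\begin{equation}\label{test}
\Obar(f)\cdot\Lbar_1\cdots\Lbar_d=r_v\int_{S(\C)}f\,c_1(\Lbar_1)\cdots c_1(\Lbar_d).
\end{equation}
This holds on models by definition. It passes to the limit because $f$ is bounded and, by \eqref{mass}, no mass escapes to the boundary.

\medskip\noindent{\bf Siu's inequality.} For nef $\Lbar$ and $\Mbar$,
\begin{equation}\label{Siu}
\Lbar^{d+1}>(d+1)\,\Lbar^d\cdot\Mbar\quad\Longrightarrow\quad h_{\Lbar}\geq h_{\Mbar}\ \text{ on a dense Zariski open set}.
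\end{equation}
With rational coefficients, $\Lbar-\Mbar$ has positive arithmetic volume by \cite[Theorem 5.2.2]{YZ}. So a multiple has a nonzero effective section, and the inequality holds off its divisor. For real coefficients, put $\overline A=\Dbar_V+\one$ and take a small $\delta>0$. In the order given by the cone of pairs $(q,a)$, choose rational classes
$$\Lbar\leq\Lbar'\leq\Lbar+\delta\overline A,\qquad \Mbar+\delta\overline A\leq\Mbar'\leq\Mbar+2\delta\overline A .$$
The strict inequality persists for $\Lbar'$ and $\Mbar'$, and $h_{\Lbar'}\geq h_{\Mbar'}$ implies $h_{\Lbar}\geq h_{\Mbar}$.

\medskip\noindent{\bf The Hodge index theorem.} For nef $\Lbar_2,\dots,\Lbar_d$, the pairing
\begin{equation}\label{pairing}
(\Mbar,\Mbar')=\Mbar\cdot\Mbar'\cdot\Lbar_2\cdots\Lbar_d
\end{equation}
has at most one positive eigenvalue on any finite-dimensional space of integrable classes. Indeed, on a normal projective variety with the $L_i$ big, the main theorem of \cite{YZ:Hodge} says that $(\Mbar,\Mbar)\leq0$ whenever $M\cdot L_2\cdots L_d=0$, and this is a single linear condition. Our Gram matrices are limits of Gram matrices on projective models, where we may add a small ample class to each $\Lbar_i$. The bound on the number of positive eigenvalues is preserved in the limit.

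\subsection{Essential minima}

\begin{lemma}\label{minima}
Let $W\subset V$ be a subspace.
\begin{enumerate}
\item If $\rk W=d$, then $h_V\leq C_W(h_W+1)$ on a dense Zariski open set, for some constant $C_W$.
\item If $\rk W=\dim W$, then $\ess(h_W)=0$.
\item The essential minimum of $h_V$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the class $\Lbar=\Dbar_W+\one$ satisfies $\Lbar^{d+1}\geq(d+1)D_W^d>0$. Apply \eqref{Siu} with $\Mbar$ a small multiple of $\Dbar_V$.

For (2), as $\rk V=d$, we may enlarge $W$ so that $\rk W=\dim W=d$. A rational subspace $W'$ close to $W$ also has Betti rank $d$. The Betti coordinates of a basis of $W'$ in $E(k)$ are then real local coordinates on some open set. The points where they are all rational are dense in that set. These points are isolated solutions of torsion equations, and so they are algebraic. Thus $h_{W'}$ vanishes on a Zariski dense subset of $S(\Kbar)$. At those of its zeros that lie in the open set of (1), we get $h_W\leq\operatorname{dist}(W,W')\,C_W(h_W+1)$ from \eqref{continuity}. Now let $W'\to W$.

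Part (3) follows by applying (1) and (2) to one subspace with $\rk W=\dim W=d$.
\end{proof}

In particular, every nef class $\Lbar$ has finite essential minimum. Taking $\Mbar$ to be a multiple of $\one$ in \eqref{Siu}, we obtain Zhang's inequality
\begin{equation}\label{Zhang}
\Lbar^{d+1}\leq(d+1)\,\ess(h_{\Lbar})\,L^d,
\end{equation}
which is valid even if $L^d=0$.

\subsection{The intersection number as a multiquadratic form}

\begin{proposition}\label{upper}
The number $\Dbar_{X_0}\cdots\Dbar_{X_d}$ is zero if the $X_i$ are linearly dependent. If they are a basis of $W$, then
\begin{equation}\label{Gram}
\Dbar_{X_0}\cdots\Dbar_{X_d}=\frac{\Dbar_W^{d+1}}{(d+1)!}\,\det\big(\langle X_i,X_l\rangle\big).
\end{equation}
In all cases, $\Dbar_{X_0}\cdots\Dbar_{X_d}\leq(d+1)\ess(h_V)\,R(X_0,\dots,X_d)$.
\end{proposition}

\begin{proof}
Suppose that $X_1,\dots,X_d$ span a subspace of Betti rank $d$. By Lemma \ref{minima}(2) and \eqref{Zhang}, we have $(\Dbar_{X_1}+\dots+\Dbar_{X_d})^{d+1}=0$. Each term in the expansion is non-negative, so
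$$\Dbar_{X_1}^2\cdot\Dbar_{X_2}\cdots\Dbar_{X_d}=0 .$$
Such tuples are dense in $V^d$, so this identity holds for all tuples.

The product $\Dbar_{X_0}\cdots\Dbar_{X_d}$ is a positive semidefinite quadratic form in each argument. We have just seen that the other arguments are isotropic for this form, so they lie in its radical. Hence the product is unchanged when a multiple of one argument is added to another. This proves the first assertion and reduces \eqref{Gram} to the case of an orthonormal basis, where it follows by expanding $\Dbar_W^{d+1}$. The last assertion is \eqref{Zhang} for $\Dbar_W$, since $h_W\leq h_V$.
\end{proof}

The next inequality is the source of our lower bound.

\begin{proposition}\label{Hodge}
Let $X_0,\dots,X_d\in V$, with $\sigma_i$ as in \eqref{tensor}. Assume that $\sigma_0$ and $\sigma_1$ are nonzero, and put $\mu_i=|\sigma_i|^2/\|\sigma_i\|^2$ for $i=0,1$. For every $f$ as in \eqref{test},
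$$\big(\Dbar_{X_0}\cdots\Dbar_{X_d}\big)\left|\int f\,dd^cf\wedge\omega_{X_2}\wedge\dots\wedge\omega_{X_d}\right|\;\geq\;\frac{r_v}2\,\|\sigma_0\|^2\|\sigma_1\|^2\left(\int f\,(\mu_0-\mu_1)\right)^2 .$$
\end{proposition}

\begin{proof}
Use the pairing \eqref{pairing} with $\Lbar_i=\Dbar_{X_i}$. The class $\one$ is isotropic, and it is not in the radical because $(\one,\Dbar_{X_1})=\|\sigma_0\|^2$. There is at most one positive eigenvalue, so the pairing is negative semidefinite on the orthogonal complement of $\one$. That complement contains $\Obar(f)$ and
$$\Mbar=\|\sigma_0\|^{-2}\,\Dbar_{X_1}-\|\sigma_1\|^{-2}\,\Dbar_{X_0}.$$
By Proposition \ref{upper}, we have $(\Mbar,\Mbar)=-2\|\sigma_0\|^{-2}\|\sigma_1\|^{-2}\,\Dbar_{X_0}\cdots\Dbar_{X_d}$. The claim is now the Cauchy--Schwarz inequality for $\Mbar$ and $\Obar(f)$, evaluated by \eqref{test}.
\end{proof}

\section{Relations among Betti forms}\label{relations}

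\subsection{Monodromy}
The following lemma does not use the auxiliary sections of \S\ref{notation}. It holds for the Legendre curve with non-constant parameter over any smooth irreducible base.

\begin{lemma}\label{independence}
Let $P_1,\dots,P_m$ be independent sections, with logarithms $\xi_l=x_l+y_l\tau$. Let $\mathcal R$ be the $\C$-algebra generated by $\tau$, by the first derivatives of $\tau$ and the $\xi_l$ along algebraic vector fields, and by the complex conjugates of these functions. Then $y_1,\dots,y_m$ are algebraically independent over $\mathcal R$.
\end{lemma}

\begin{proof}
Deck transformations act by substitutions
$$(\tau,\xi_l)\longmapsto\left(\frac{a\tau+b}{c\tau+e},\ \frac{\xi_l+u_l+v_l\tau}{c\tau+e}\right).$$
The resulting subgroup of $\mathrm{SL}_2\ltimes(\C^2)^m$ is Zariski dense. This is well known (see \cite{Andre}), and we recall the reason. The closure is defined over $\Q$, and it maps onto $\mathrm{SL}_2$ because $\lambda$ is non-constant. The kernel is an $\mathrm{SL}_2$-stable rational subspace of $(\C^2)^m$. If it were proper, the monodromy of some nontrivial integer combination $P$ of the $P_l$ would have closure isomorphic to $\mathrm{SL}_2$. This group would have a unique, hence rational, fixed point in the affine plane of Betti coordinates. A nonzero multiple of $P$ would then have a single-valued logarithm, and so be torsion by Manin's theorem of the kernel \cite{Manin}.

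Now take a polynomial relation among the $y_l$ over $\mathcal R$. Substitute $y_l=(\xi_l-\bar\xi_l)/(\tau-\bar\tau)$ and clear denominators. Evaluate the holomorphic functions at $t$ and the antiholomorphic ones at $t'$. The result $\Phi(t,t')$ is holomorphic in $t$, antiholomorphic in $t'$, and zero on the diagonal. So it vanishes identically.

Algebraic vector fields commute with deck transformations. Hence $\Phi$ remains zero when a monodromy substitution is applied to the holomorphic functions alone. After multiplication by a power of $c\tau+e$, this is a polynomial condition on the substitution. By density, it holds for all the translations $\xi_l\mapsto\xi_l+u_l$ with $u_l\in\C$. These fix the generators of $\mathcal R$. Setting $t'=t$, we see that the original polynomial vanishes at $(y_l+u_l/(\tau-\bar\tau))_l$ for all $u\in\C^m$. So its coefficients are zero.
\end{proof}

\begin{cor}\label{dtau}
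Let $W\subset V$ be a subspace.
\begin{enumerate}
\item If $\rk W<\dim W$, then $d\tau\in\alpha_t(W_\C)$ for almost every $t$.
\item If $\dim W\geq d$, then $D_{P_*}\cdot D_W^{d-1}\leq C\,D_W^d$, with $C$ independent of $W$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $b\in V^*$ and $\zeta\in\bigwedge^pV$, and let $\iota_b$ denote contraction. Replacing $y_X$ by $y_X+b(X)$, while keeping $d\xi_X$ fixed, changes $\alpha(\zeta)$ into $\alpha(\zeta)-d\tau\wedge\alpha(\iota_b\zeta)$. We apply Lemma \ref{independence} to the coefficients of $\alpha(\zeta)$ in an algebraic frame and find that
\begin{equation}\label{contraction}
\alpha(\zeta)\equiv0\quad\Longrightarrow\quad d\tau\wedge\alpha(\iota_b\zeta)\equiv0 .
\end{equation}

For (1), choose independent $X_0,\dots,X_p\in W$ with $\alpha(X_0\wedge\dots\wedge X_p)\equiv0$ and $p$ minimal. Then $\alpha(X_1\wedge\dots\wedge X_p)$ is nonzero almost everywhere, and its product with $d\tau$ vanishes by \eqref{contraction}.

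For (2), \eqref{contraction} shows that the bilinear map $(b,\zeta)\mapsto\alpha(P_*\wedge\iota_b\zeta)$ on $V^*\times\bigwedge^dV$ factors through $V^*\times\mcF$. Therefore $\|\alpha(P_*\wedge\iota_b\zeta)\|\leq C\,|b|\,\|\alpha(\zeta)\|$. For orthonormal $X_1,\dots,X_d$, the choice $b=\langle X_1,\cdot\rangle$ gives
$$D_{P_*}\cdot D_{X_2}\cdots D_{X_d}\leq C^2\,D_{X_1}\cdots D_{X_d}.$$
Sum this over the $d$-tuples of distinct elements of an orthonormal basis of $W$.
\end{proof}

\subsection{Ax's theorem}
We use the following form of the theorem of Ax \cite{Ax}. Let $A$ be a complex abelian variety, and let $F$ be an irreducible analytic germ in $\operatorname{Lie}A$. If $\exp F$ lies in no translate of a proper abelian subvariety, then the Zariski closures satisfy
$$\dim F^{\mathrm{Zar}}+\dim(\exp F)^{\mathrm{Zar}}\geq\dim A+\dim F .$$

\begin{lemma}\label{Ax}
Let $E_0$ be a complex elliptic curve without complex multiplication, and let $Y\to E_0^m$ be a morphism from a smooth irreducible variety. Let $\gamma_t:\C^m\to T_t^*Y$ be the pullback of invariant forms, and let $U\subset\C^m$ be a complex subspace. For almost every $t\in Y$, there is a subspace $U'\subset\C^m$ defined over $\Q$ such that $\gamma_t(U')\subset\gamma_t(U)$ and
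$$\dim\gamma_t(U)=\dim\gamma_t(U')+\dim U/(U\cap U').$$
\end{lemma}

\begin{proof}
By generic smoothness, we may replace $Y$ by a smooth open subset of its image. Take $t$ where $\gamma_t$ has its maximal rank on $U$ and on each subspace defined over $\Q$. Let $F\subset Y$ be the germ at $t$ of the common level set of local primitives of the forms in $U$. It is smooth, of dimension $\dim Y-\dim\gamma_t(U)$.

Let $A$ be the smallest abelian subvariety with $F\subset t+A$, and let $U'$ be the annihilator of $\operatorname{Lie}A$. It is defined over $\Q$, as $E_0$ has no complex multiplication. It vanishes on $T_tF$, so $\gamma_t(U')\subset\gamma_t(U)$.

The logarithm of $F-t$ lies in a subspace of $\operatorname{Lie}A$ of codimension $\dim U/(U\cap U')$. The germ $F$ lies in the algebraic set $Y\cap(t+A)$, which has dimension $\dim Y-\dim\gamma_t(U')$ at $t$. Ax's theorem gives
$$\dim\gamma_t(U)\geq\dim\gamma_t(U')+\dim U/(U\cap U').$$
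The opposite inequality is linear algebra.
\end{proof}

For rational $W$, the next formula is a form of Gao's description of the Betti rank \cite{Gao}.

\begin{proposition}\label{rank}
Let $\Lambda\subset V$ be rational, and let $W\subset\Lambda$ satisfy $\rk W<\dim W$. There is a rational subspace $V'\subset\Lambda$ with
$$\rk W=\dim\pi_{V'}(S)+\dim W/(W\cap V').$$
\end{proposition}

\begin{proof}
For almost every $t$, the curve $E_t$ has no complex multiplication, the space $\alpha_t(W_\C)$ has dimension $\rk W$ and contains $d\tau$, and $\dim\Omega_t(V')=\dim\pi_{V'}(S)$ for all rational $V'$. By Fubini's theorem, these conditions hold almost everywhere on some component $Y$ of a fiber of $\lambda$. Apply Lemma \ref{Ax} to the map on $Y$ given by a basis of $\Lambda$, with $U=W_\C$. Here $\gamma_t$ is $\alpha_t$ modulo $d\tau$. Writing $U'=V'_\C$, we have $\dim\gamma_t(U)=\rk W-1$ and $\dim\gamma_t(U')=\dim\pi_{V'}(S)-1$.
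\end{proof}

\section{Limits of subspaces}\label{limits}

\subsection{Graded Betti forms}
A {\bf grading} is a decomposition $V=V^0\oplus\dots\oplus V^s$ into rational subspaces with $P_*\in V^0$. We write $w=\sum w^i$ accordingly, and put $V_i=V^0\oplus\dots\oplus V^i$. After shrinking $S$, each $\pi_{V_i}$ is a submersion onto a smooth variety $S_i$. The spaces $\Omega_t(V_i)$ then form subbundles
$$0=\Omega_{-1}\subset\Omega_0\subset\dots\subset\Omega_s=T^*S .$$
Let $d_i$ be the rank of $\Omega_i/\Omega_{i-1}$, and define
$$\beta_t:V_\C\longrightarrow\bigoplus_i(\Omega_i/\Omega_{i-1})_t,\qquad\beta_t(w)=\big(\alpha_t(w^i)\bmod\Omega_{i-1}\big)_i .$$
The top exterior power of the target is canonically $\bigwedge^dT_t^*S$. With this identification,
\begin{equation}\label{component}
\beta(w_1)\wedge\dots\wedge\beta(w_d)=\alpha(\zeta)\in\mcF,
\end{equation}
where $\zeta$ is the component of $w_1\wedge\dots\wedge w_d$ in $\bigotimes_i\bigwedge^{d_i}V^i$.

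A {\bf system of scales} consists of positive sequences $\rho_{0,n},\dots,\rho_{s,n}$ with $\rho_{0,n}=1$ and $\rho_{i,n}/\rho_{i-1,n}\to\infty$. Let $\Theta_n$ be multiplication by $\rho_{i,n}$ on $V^i$, and put $\Pi_n=\prod_i\rho_{i,n}^{d_i}$.

\begin{lemma}\label{wedge}
If $\Theta_nw_{l,n}\to w_l$ for $l=1,\dots,d$, then
$$\Pi_n\,\alpha(w_{1,n}\wedge\dots\wedge w_{d,n})\longrightarrow\beta(w_1)\wedge\dots\wedge\beta(w_d)\quad\text{in }\mcF .$$
\end{lemma}

\begin{proof}
On the summand $\bigotimes_i\bigwedge^{e_i}V^i$ of $\bigwedge^dV$, the map $\Pi_n\bigwedge^d\Theta_n^{-1}$ is multiplication by $\prod_i\rho_{i,n}^{d_i-e_i}$. The map $\alpha$ kills this summand unless $e_0+\dots+e_i\leq d_0+\dots+d_i$ for all $i$. Under these inequalities, the factor tends to $0$ unless $e_i=d_i$ for all $i$, and in that case it equals $1$.
\end{proof}

\subsection{Non-degeneracy of the limit}
Given a grading, we call a subspace $W\subset V$ of dimension $d+1$ {\bf admissible} if, for almost every $t$, the restriction of $\beta_t$ to $W_\C$ is surjective and its restriction to $N_\C$ is injective, where
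$$N=\{w\in W: w^0=0\}.$$

\begin{proposition}\label{limit}
Let $W_n\subset V$ be subspaces of dimension $d+1$ and Betti rank $d$. After passing to a subsequence, there are a grading and a system of scales for which $\Theta_nW_n$ converges to an admissible subspace $W$.
\end{proposition}

\begin{proof}
{\bf Step 1: The scales.} Choose an orthonormal basis of $W_n$, and write $X_{I,n}$ for the wedge product of the basis vectors with indices in $I$. Define a seminorm on $V$ by
\begin{equation}\label{seminorm}
\|X\|_n^2=\frac{\sum_{|I|=d-1}\|\alpha(X\wedge X_{I,n})\|^2}{\sum_{|J|=d}\|\alpha(X_{J,n})\|^2}=d\,\frac{D_X\cdot D_{W_n}^{d-1}}{D_{W_n}^d}.
\end{equation}
Since $E(k)$ is countable, we may assume that $(1+\|P\|_n)/(1+\|Q\|_n)$ converges in $[0,\infty]$ for all $P,Q\in E(k)$. For fixed $Q$, the points $P$ for which the limit is finite form a saturated subgroup, and these subgroups are nested. So we obtain a flag of rational subspaces $V_0\subsetneq\dots\subsetneq V_s=V$ and a system of scales such that $\|\cdot\|_n$ is bounded on $V_0$ and
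\begin{equation}\label{size}
\|P\|_n\asymp\rho_{i,n}\quad\text{for each $P\in E(k)$ in $V_i\setminus V_{i-1}$},\quad i\geq1 .
\end{equation}
Corollary \ref{dtau}(2) shows that $P_*\in V_0$. We split the flag over $\Q$ to get a grading, and we pass to a subsequence so that $\Theta_nW_n$ converges to some $W$ in the Grassmannian.

\medskip\noindent{\bf Step 2: Pointwise estimates.} For almost every $t$, all the maps $\alpha_t:W_{n,\C}\to T_t^*S$ are onto. Consider the quotient norms
$$\|\eta\|_{n,t}=\min\{|z|:z\in W_{n,\C},\ \alpha_t(z)=\eta\}.$$
They satisfy
$$\|\eta\|_{n,t}^2=\frac{\sum_{|I|=d-1}|\eta\wedge\alpha_t(X_{I,n})|^2}{\sum_{|J|=d}|\alpha_t(X_{J,n})|^2},$$
as one sees after a unitary change of basis that puts one basis vector in the kernel.

For each $P\in E(k)$, the numerator and denominator of \eqref{seminorm} are the squared norms of two tuples of elements of $\mcF$. After a further diagonal extraction, each such tuple is either always zero or, once divided by its norm, converges to a nonzero tuple. A nonzero element of $\mcF$ vanishes only on a null set. Hence, for almost every $t$,
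\begin{equation}\label{pointwise}
\|\alpha_t(P)\|_{n,t}\asymp\|P\|_n\quad\text{as $n\to\infty$, for each }P\in E(k).
\end{equation}

Fix such a $t$ with $\alpha_t(P_*)\neq0$. Split the flag $(\Omega_i)$ at $t$, thus identifying $T_t^*S$ with the target of $\beta_t$. Let $\Theta_n'$ be multiplication by $\rho_{i,n}$ on the $i$-th summand. Since $\alpha_t$ maps $V_{i,\C}$ onto the fiber of $\Omega_i$, we have
\begin{equation}\label{rescale}
\Theta_n'\,\alpha_t\,\Theta_n^{-1}\longrightarrow\beta_t\qquad\text{and}\qquad\|\eta\|_{n,t}\leq C_t\,|\Theta_n'\eta|\quad\text{for all }\eta .
\end{equation}
The second statement follows from \eqref{size} and \eqref{pointwise}, with any fixed norm on $T_t^*S$.

\medskip\noindent{\bf Step 3: Injectivity.} By real analyticity, the rank of $\beta_t$ on a fixed subspace is constant almost everywhere. Suppose that $\beta_t$ is almost nowhere injective on $N_\C$. Let $l$ be the least index for which it is almost nowhere injective on $(N\cap V_l)_\C$. Then $l\geq1$, because $N\cap V_0=0$.

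By Fubini's theorem, we can choose a component $Y$ of a fiber of $\pi_{V_{l-1}}$ on which all the preceding statements hold almost everywhere, and over which $\mcE$ is a constant curve $E_0$ without complex multiplication. The forms $d\tau$ and $\alpha(X)$, for $X\in V_{l-1}$, are pulled back from $S_{l-1}$. So the space
$$N'=\{w\in(N\cap V_l)_\C:\ \beta_t(w^i)=0\text{ for all }i<l\}$$
does not depend on $t\in Y$. Put $U=\{w^l:w\in N'\}$.

A basis of $V^l$ in $E(k)$ defines a map $Y\to E_0^m$. Since $T_t^*Y=T_t^*S/\Omega_{l-1}$, the associated map $\gamma_t$ is $\beta_t$ on $V^l_\C$. A nonzero $w\in(N\cap V_l)_\C$ with $\beta_t(w)=0$ belongs to $N'$, and $w^l\neq0$ by the minimality of $l$. So $\gamma_t$ is not injective on $U$, and the subspace $U'$ in Lemma \ref{Ax} is nonzero. We obtain a point $t\in Y$ satisfying \eqref{pointwise} and \eqref{rescale}, a non-torsion point $P\in E(k)$ lying in $V^l$, and a vector $w\in N'$, with
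$$\beta_t(P)=\beta_t(w).$$

Choose $w_n\in W_{n,\C}$ with $\Theta_nw_n\to w$. As $w^0=0$, we have $w_n\to0$. By \eqref{rescale}, $\Theta_n'\alpha_t(P/\rho_{l,n}-w_n)\to0$, and so
$$\rho_{l,n}^{-1}\|\alpha_t(P)\|_{n,t}\leq\|\alpha_t(w_n)\|_{n,t}+o(1)\leq|w_n|+o(1)\longrightarrow0 .$$
This contradicts \eqref{size} and \eqref{pointwise}.

\medskip\noindent{\bf Step 4: Surjectivity.} Take $t$ as in Step 2, with $\beta_t$ injective on $N_\C$, and let $\eta\in T_t^*S$. By \eqref{rescale}, there is a bounded sequence $z_n\in W_{n,\C}$ with $\Theta_n'\alpha_t(z_n)=\eta$. The component of $\Theta_nz_n$ in $V^0_\C$ is bounded. If $\Theta_nz_n$ were unbounded, then $\Theta_nz_n/|\Theta_nz_n|$ would accumulate at a unit vector of $N_\C$ killed by $\beta_t$, which is impossible. So $\Theta_nz_n$ accumulates at some $z\in W_\C$, and $\beta_t(z)=\eta$.
\end{proof}

\section{Inequality of measures}\label{measures}

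Fix a grading, and write $\pi=\pi_{V_0}:S\to S_0$. The test functions in the proof of Theorem \ref{main} will be pulled back from $S_0$, so we need two measures that remain distinct after pushing forward by $\pi$.

\begin{proposition}\label{distinct}
Every admissible subspace $W$ has a basis $w_0,\dots,w_d$ such that
$$\sigma_0=\beta(w_1)\wedge\beta(w_2)\wedge\dots\wedge\beta(w_d)\quad\text{and}\quad\sigma_1=\beta(w_0)\wedge\beta(w_2)\wedge\dots\wedge\beta(w_d)$$
are nonzero, and the probability measures $\mu_i=|\sigma_i|^2/\|\sigma_i\|^2$ satisfy $\pi_*\mu_0\neq\pi_*\mu_1$.
\end{proposition}

\begin{proof}
{\bf Step 1: The basis.} Take a basis $w_0,\dots,w_d$ of $W$ in which $w_{p+1},\dots,w_d$ is a basis of $N$. Then $w_0^0,\dots,w_p^0$ are independent. Fix a point $t$ as in the definition of admissibility. The kernel of $\beta_t$ on $W_\C$ is a line not contained in $N_\C$. After permuting $w_0,\dots,w_p$, we may therefore assume that $\sigma_0(t)\neq0$.

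Expand $d\tau\in\Omega_0$ in the basis $\beta_t(w_1),\dots,\beta_t(w_d)$. The elements of $\beta_t(N_\C)$ have no component in $\Omega_0$, so one of $w_1,\dots,w_p$ has a nonzero coefficient. We may assume it is $w_1$. Then
$$\kappa=d\tau\wedge\beta(w_2)\wedge\dots\wedge\beta(w_d)\not\equiv0 .$$

Choose a linear form $b$ on $V^0$ with $b(w_0^0)=1$ and $b(w_l^0)=0$ for $l\geq1$. For $u\in\R$ and $X\in V^0$, put
$$\alpha_u(X)=d\xi_X-\big(y_X+u\,b(X)\big)\,d\tau .$$
Let $\sigma_i(u)$ be the form obtained by using $\alpha_u$ in place of $\alpha$ on $V^0$ in the definition of $\beta$. By the choice of $b$,
\begin{equation}\label{shift}
\sigma_0(u)=\sigma_0,\qquad\sigma_1(u)=\sigma_1-u\kappa .
\end{equation}

\medskip\noindent{\bf Step 2: Integration along the fibers.} We use resolution of singularities and generic smoothness. After shrinking $S_0$ and $S$, the map $\pi$ extends to a smooth projective morphism $\bar\pi:\bar S\to S_0$, with $S$ dense in $\bar S$, and the sections extend to $\bar S$. Work over a small ball $\Delta\subset S_0(\C)$, on which we fix $\tau$ and logarithms for $V^0$.

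Let $P_J$ run over the wedge products of $d-d_0$ elements of a basis of $V^1\oplus\dots\oplus V^s$. As in \eqref{component}, there are $\zeta_{i,J}\in\bigwedge^{d_0}V^0$, independent of $u$, with
$$\sigma_i(u)=\sum_J\alpha_u(\zeta_{i,J})\wedge\alpha(P_J).$$
The first factors are pulled back from $\Delta$. So, for a constant $c_0$ depending only on $d$ and $d_0$,
\begin{equation}\label{push}
\pi_*|\sigma_i(u)|^2=\frac{c_0}{(\operatorname{Im}\tau)^d}\sum_{J,J'}g_{JJ'}\;\alpha_u(\zeta_{i,J})\wedge\overline{\alpha_u(\zeta_{i,J'})},
\end{equation}
where $g_{JJ'}$ is the integral of $\alpha(P_J)\wedge\overline{\alpha(P_{J'})}$ along the fibers of $\bar\pi$.

For any section $P$, the forms $dx_P$ and $dy_P$ are smooth, closed and single-valued on $\bar\pi^{-1}(\Delta)$. The fiber integral of a product of $2(d-d_0)$ such forms is constant on $\Delta$, by Stokes' theorem. As $\alpha(P)=dx_P+\tau\,dy_P$, we conclude that
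$$g_{JJ'}\in\C[\tau,\bar\tau].$$

\medskip\noindent{\bf Step 3: Algebraic independence.} Suppose that $\pi_*|\sigma_1|^2=a\,\pi_*|\sigma_0|^2$ for a constant $a\geq0$. Write this identity in an algebraic frame on $S_0$, using \eqref{push} with $u=0$. It becomes a polynomial relation among the coordinates $y_P$ of a basis of $V^0$, with coefficients in the algebra $\mathcal R$ of Lemma \ref{independence} for $S_0$. It continues analytically from $\Delta$ to the universal cover. By the lemma, it still holds when each $y_P$ is replaced by $y_P+u\,b(P)$. So \eqref{shift} gives
$$\pi_*|\sigma_1-u\kappa|^2=a\,\pi_*|\sigma_0|^2\quad\text{on $\Delta$, for all }u\in\R .$$
The coefficient of $u^2$ is $\pi_*|\kappa|^2$. Thus the real-analytic form $\kappa$ vanishes on $\pi^{-1}(\Delta)$, contrary to Step 1.

No such constant $a$ exists, so $\sigma_1\neq0$ and $\pi_*\mu_0\neq\pi_*\mu_1$.
\end{proof}

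\section{Proofs of the main theorems}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
The upper bound is part of Proposition \ref{upper}, and the lower bound is clear when $R=0$. When $R>0$, the ratio $\Dbar_{X_0}\cdots\Dbar_{X_d}/R(X_0,\dots,X_d)$ depends only on the span of the $X_i$, by \eqref{Gram}. Suppose that it tends to $0$ along a sequence of subspaces $W_n$ of positive Betti volume.

Proposition \ref{limit} gives a grading, a system of scales, and an admissible limit $W$ of $\Theta_nW_n$. Let $w_i$, $\sigma_i$ and $\mu_i$ be as in Proposition \ref{distinct}. Choose $w_{i,n}\in W_n$ with $\Theta_nw_{i,n}\to w_i$. These vectors are bounded, and they form a basis of $W_n$ for large $n$. Let $\sigma_{i,n}$ be the wedge product of the $\alpha(w_{l,n})$ with $l\neq i$. By Lemma \ref{wedge}, each sequence $\Pi_n\sigma_{i,n}$ converges in $\mcF$. So \eqref{tensor} gives
\begin{equation}\label{R small}
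R(w_{0,n},\dots,w_{d,n})=O(\Pi_n^{-2}).
\end{equation}
For $i=0,1$, the limit is $\sigma_i\neq0$. Hence $\|\sigma_{i,n}\|\asymp\Pi_n^{-1}$, and the measures $|\sigma_{i,n}|^2/\|\sigma_{i,n}\|^2$ converge to $\mu_i$ in total variation.

The form $\omega_{V_0}$ is pulled back from $S_0(\C)$, where it is positive definite on an open set of full measure. The measures $\pi_*\mu_0$ and $\pi_*\mu_1$ are absolutely continuous and distinct. So there is a smooth function $\varphi$, with compact support in that open set, such that $f=\varphi\circ\pi$ satisfies
$$\int f\,(\mu_0-\mu_1)\neq0 .$$
The function $f$ extends smoothly to any projective model of $S$ that maps to a compactification of $S_0$. Moreover, $-C\omega_{V_0}\leq f\,dd^cf\leq C\omega_{V_0}$ for some $C$. Since $\Theta_n$ is the identity on $V_0$, another application of Lemma \ref{wedge} gives
$$\left|\int f\,dd^cf\wedge\omega_{w_{2,n}}\wedge\dots\wedge\omega_{w_{d,n}}\right|\leq C\int\omega_{V_0}\wedge\omega_{w_{2,n}}\wedge\dots\wedge\omega_{w_{d,n}}=O(\Pi_n^{-2}).$$
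Proposition \ref{Hodge} now provides a constant $c'>0$ such that
$$\Dbar_{w_{0,n}}\cdots\Dbar_{w_{d,n}}\geq c'\,\Pi_n^{-2}$$
for large $n$. Together with \eqref{R small}, this contradicts the choice of the $W_n$. \qed

\subsection{Proof of Theorem \ref{gap}}
Part (1) is Lemma \ref{minima}(2). A change of inner product changes the functions $h_W$ by uniformly bounded factors. So for part (2) we may assume that the inner product takes rational values on $E(k)$.

Suppose first that $\dim W=d+1$ and $\rk W=d$. Theorem \ref{main} gives $\Dbar_W^{d+1}\geq c\,D_W^d>0$. We expand $\Dbar_W^d$ in an orthonormal basis and apply Proposition \ref{upper}, inequality \eqref{tensor} and Corollary \ref{dtau}(2). This gives
$$\Dbar_W^d\cdot(\Dbar_{P_*}+\one)\leq C\big(D_W^d+D_{P_*}\cdot D_W^{d-1}\big)\leq C'D_W^d,$$
with constants independent of $W$. If $0<\delta<c/((d+1)C')$, then \eqref{Siu} shows that $h_W\geq\delta(h_{P_*}+1)$ on a dense Zariski open set. By \eqref{Tate}, this proves (2) for all such $W$, with a single $\eps$.

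We claim that the same $\eps$ works for any $W$ with $\rk W<\dim W$. Since $h_W$ increases with $W$, we may assume that $W$ is minimal with this property. Then $\dim W=p+1$, where $p=\rk W$. Let $V'$ be given by Proposition \ref{rank} with $\Lambda=V$. The formula there implies that
$$\dim(W\cap V')>\dim\pi_{V'}(S)\geq\rk(W\cap V').$$
By minimality, $W\subset V'$. Hence $\dim\pi_{V'}(S)=p$, and $\alpha_t(W_\C)=\Omega_t(V')$ almost everywhere.

The orthogonal complement of $V'$ is rational, and $\rk V=d$. So we can choose $Q_1,\dots,Q_{d-p}\in E(k)$, orthogonal to $V'$ and to each other, such that $\widetilde W=W\oplus\bigoplus_i\R Q_i$ has Betti rank $d$. Its dimension is $d+1$. Let $S^\circ$ be a dense Zariski open set on which $h_{\widetilde W}\geq\eps H$, the map $\pi_{V'}$ has rank $p$, and the map $(\pi_{V'},Q_1,\dots,Q_{d-p})$ has rank $d$.

Take $t\in S^\circ(\Kbar)$, and let $Y\subset S^\circ$ be the fiber of $\pi_{V'}$ through $t$. The $Q_i$ define an \'etale map $Y\to E_t^{d-p}$. Its image is open, so there is a point $t'\in Y(\Kbar)$ at which all the $Q_i$ are torsion. The functions $h_W$ and $H$ are constant on $Y$. Therefore
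$$h_W(t)=h_W(t')=h_{\widetilde W}(t')\geq\eps H(t')=\eps H(t),$$
as required. \qed

\subsection{Proof of Theorem \ref{scheme}}
Let $S$ be a generically finite cover of an open subset of $Z$ satisfying the assumptions of \S\ref{notation}. It suffices to prove that the preimages in $S$ of the three sets are not Zariski dense. The coordinates of $\mcE^m$ give independent points $P_1,\dots,P_m\in E(k)$. Let $\Lambda$ be their real span, and choose an inner product on $V$ for which they are orthonormal. Then $h_\Lambda=\hat h$. Let $2\eps$ be the constant of Theorem \ref{gap}.

A flat subgroup scheme $G$ of codimension at least $r$ lies in the kernel of an integer matrix of rank $r$ \cite[Lemma 2.2]{BC}. The rows of this matrix span a subspace $W_G\subset\Lambda$ of dimension $r$. If $z'\in G$ is in the fiber of $z$, then $W_G$ takes the same values on $z$ and on $z-z'$. The trace of a positive semidefinite form on a subspace is at most its full trace, so $h_{W_G}(z)\leq\hat h(z-z')$. Thus
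$$h_{W_G}\leq\eps H\quad\text{on the preimage of }T(G,\eps).$$
Part (1) now follows from Theorem \ref{gap}.

Suppose that the set in (2) or (3) is Zariski dense, where $r=d+1$ in the case of (2). Its preimage contains a sequence $t_n$ that eventually leaves every proper closed subset of $S$. Choose subgroups $G_n$ whose tubes contain the images of the $t_n$. After passing to a subsequence, $W_{G_n}$ converges to a subspace $W\subset\Lambda$ of dimension $r>d$. By \eqref{continuity} and Theorem \ref{gap},
\begin{equation}\label{last}
2\eps H(t_n)\leq h_W(t_n)\leq\eps H(t_n)+o\big(h_\Lambda(t_n)\big)
\end{equation}
for large $n$. This is impossible if $h_\Lambda(t_n)=O(H(t_n))$, which proves (2).

For (3), let $V'\subset\Lambda$ be given by Proposition \ref{rank}, and put $e=\dim V'$. An integral basis of $V'$ defines a surjection $\phi:\mcE^m\to\mcE^e$. We have $\dim\phi(Z)=\dim\pi_{V'}(S)$, because $B$ is a curve on which $j$ is non-constant. By \eqref{projections},
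$$\rk W\geq\min\{d,\,e+d-r\}+\max\{0,\,r-e\}=d .$$
So Lemma \ref{minima}(1) gives $h_\Lambda(t_n)\leq C_W(h_W(t_n)+1)$ for large $n$. With the second inequality of \eqref{last}, this implies that $h_\Lambda(t_n)=O(H(t_n))$, and we reach the same contradiction. \qed

\end{document}
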